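\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Localization at Arbitrarily Weak Coupling in the Multi-Frequency Quasi-Periodic Discrete Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation
$${\rm i}\dot q_n=-(q_{n+1}+q_{n-1})+\lambda V(\theta+n\omega)q_n,\quad n\in\Z,$$
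with $V$ real-analytic on $\T^d$ and $d\geq2$. For small $\lambda$, the motion is known to be ballistic on a set of frequencies of nearly full measure. We prove that, for a typical $V$ and {\it every} $\lambda\neq0$, the Lyapunov exponent is positive at {\it all} energies for the rationally independent frequencies in an {\it open and dense} set. Almost every frequency in this set gives Anderson localization on the whole spectrum, and the diffusion norm then grows more slowly than any power of $t$. For the sum of two cosines we obtain a non-empty open set of such frequencies at every coupling. We also show that every trigonometric polynomial which does not reduce to one frequency has, for generic $\omega$, no absolutely continuous spectrum at any non-zero coupling.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $q(t)=(q_n(t))_{n\in\Z}$ evolve according to
\begin{equation}\label{eq}
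{\rm i}\dot q_n=(Hq)_n:=-(q_{n+1}+q_{n-1})+\lambda V(\theta+n\omega)q_n,\quad n\in\Z,
\end{equation}
where $\lambda\in\R$ and $\theta,\omega\in\T^d=\R^d/\Z^d$. We take $V$ in the Banach space $C_r$ of real functions on $\T^d$ that extend holomorphically to $\{|\Im\theta|<r\}$ and continuously to its closure, with the supremum norm $|V|_r$. The frequency $\omega$ is called rationally independent if $k\cdot\omega\notin\Z$ for all $k\in\Z^d\setminus\{0\}$, and Diophantine if, for some $c,\tau>0$,
\begin{equation}\label{dio}
\dist(k\cdot\omega,\Z)\geq c|k|^{-\tau},\quad k\in\Z^d\setminus\{0\}.
\end{equation}
The spreading of the solution is measured by the diffusion norm $\|q\|_D=(\sum_n n^2|q_n|^2)^{1/2}$, which always satisfies
\begin{equation}\label{upper}
\|q(t)\|_D\leq\|q(0)\|_D+2t\,\|q(0)\|_{\ell^2}.
\end{equation}

Building on the KAM theory of Eliasson \cite{E}, Zhao \cite{Z} proved that $\|q(t)\|_D$ grows linearly when $\omega$ is Diophantine and $|\lambda V|_r$ is below a threshold depending on $c,\tau,r$. Ge and Kachkovskiy \cite{GK} later obtained the asymptotic velocity. So, for a weak potential, the motion is ballistic for a set of frequencies of measure close to one.

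For $d=1$, this metallic behaviour is robust under changes of the frequency. Below a threshold independent of $\omega$, the spectrum is purely absolutely continuous for every Diophantine frequency \cite{BJ,AJ}, and it has an absolutely continuous part for every frequency \cite{AFK}. See \cite{ZZ,GK} for the corresponding transport results.

For $d=2$, Bourgain \cite{B02} showed that the first of these statements fails: for an arbitrarily small sum of two cosines, a set of frequencies of positive measure produces some point spectrum. His construction concerns a part of the spectrum, and does not rule out absolutely continuous spectrum and ballistic motion in the rest. It leaves open whether a weak analytic potential must always let something propagate.

In the opposite direction, the Lyapunov exponent $L(E,\lambda,\omega)$ is positive at all energies when $\lambda$ is large \cite{He,SS,BG,GS,B05}. At small coupling, this is conjectured for the skew-shift \cite{Bbook}, and Avila \cite{A09} constructed limit-periodic examples. For analytic quasi-periodic potentials, positivity at one prescribed energy is a dense property \cite{A11}. To our knowledge, no analytic $V$ on a torus was known to give positivity at all energies for arbitrarily small $\lambda$.

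We show that, when $d\geq2$, this is what happens on an open and dense set. Let $\cO_\lambda(V)$ be the open set of those $\omega\in\T^d$ which have a neighbourhood $U$ such that
$$\inf\{L(E,\lambda,\omega'):\ E\in\R,\ \omega'\in U\ \text{rationally independent}\}>0.$$
Known results show that the frequencies in this set are insulating (see the Appendix).

\begin{Proposition}\label{known}
Let $V\in C_r$ and $\lambda\neq0$.
\begin{itemize}
\item[(1)] For every $\theta$ and almost every $\omega\in\cO_\lambda(V)$, the operator $H$ has pure point spectrum with exponentially decaying eigenfunctions.
\item[(2)] Let $\omega\in\cO_\lambda(V)$ be Diophantine and $\theta$ be arbitrary. Then $\|q(t)\|_D=o(t)$ whenever $\|q(0)\|_D<\infty$. If $q(0)$ has finite support, then $\|q(t)\|_D=O(t^\varepsilon)$ for every $\varepsilon>0$.
\end{itemize}
\end{Proposition}

By a {\bf random potential} we mean a random element of $C_r$ whose real Fourier coefficients are independent and have absolutely continuous laws. Their sizes are otherwise arbitrary.

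\begin{Theorem}\label{main}
Let $d\geq2$. There is a dense $G_\delta$ set $\cG\subset C_r$, which has probability one for every random potential, such that for each $V\in\cG$:
\begin{itemize}
\item[(1)] for every $\lambda\neq0$, the open set $\cO_\lambda(V)$ is dense in $\T^d$;
\item[(2)] for $\omega$ in a dense $G_\delta$ subset of $\T^d$, we have $L(E,\lambda,\omega)>0$ for all $E\in\R$ and all $\lambda\neq0$.
\end{itemize}
\end{Theorem}

Thus, for a typical weak potential, the Diophantine frequencies with ballistic motion form a nowhere dense set of nearly full measure. An arbitrarily small change of the frequency localizes every state. By KAM theory, the frequencies in (2) cannot be Diophantine.

The next result needs no genericity. It covers the sum of two cosines, and says that any second modulation, however weak, can localize the whole spectrum of the almost Mathieu operator.

\begin{Theorem}\label{explicit}
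Let $d\geq2$ and $V(\theta)=2\cos2\pi\theta_1+W(\theta_2,\dots,\theta_d)$, with $W$ real-analytic and non-constant. For every $\lambda\neq0$, the open set $\cO_\lambda(V)$ is non-empty, and its closure contains $\T\times\{0\}$.
\end{Theorem}

Finally, we determine which trigonometric polynomials keep some absolutely continuous spectrum at small coupling for all frequencies. Those of the form $f(k\cdot\theta)$ with $k\in\Z^d$ do, by \cite{AFK}. No other does.

\begin{Theorem}\label{every}
Let $V$ be a real trigonometric polynomial on $\T^d$ which is not of the form $f(k\cdot\theta)$. For $\omega$ in a dense $G_\delta$ subset of $\T^d$, the operator $H$ has no absolutely continuous spectrum for any $\lambda\neq0$ and any $\theta$.
\end{Theorem}

\begin{Remark}
We do not prove that $\cO_\lambda(V)$ is dense for every $V$ as in Theorem \ref{every}. This question remains open even for the sum of two cosines.
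\end{Remark}

\noindent{\bf Idea of proof.} On a resonance $k\cdot\omega\in\Z$, the quantity $k\cdot\theta$ is constant along orbits, so a function of $k\cdot\theta$ acts on each orbit as a shift of the energy. When $d\geq2$, a fixed resonance contains rational frequencies $\omega_*$ of arbitrarily long period. Their bands are narrower than this shift, and therefore every energy falls into a gap for some phase. The idea of shifting periodic spectra until each energy lies in a gap comes from Avila's limit-periodic construction \cite{A09}.

We then let the phase drift slowly, taking $\omega_M=\omega_*+\frac{v}{pM}$, where $p$ is the period, $v$ is a fixed Diophantine vector and $M\to\infty$. Slow drifts were also used in \cite{B02,FK}. At each energy the particle now meets a sequence of long barriers. These do not by themselves give a positive exponent, because of resonant tunnelling, which does occur when $d=1$.

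The main observation is that the $pM$-step transfer matrix is a cocycle over the {\it fixed} rotation $v$. The avalanche principle of Goldstein and Schlag \cite{GS} then applies uniformly in $M$. It reduces positivity to finding, for each energy, {\it one} non-resonant phase for a box of length $KpM$, with $K$ independent of $M$. Such a box samples $V$ only on a fixed finite union of line segments. In dimension $d\geq2$ three such sets can be made disjoint, and typically no energy is resonant for all three. For Theorem \ref{explicit}, we find the required phase explicitly, slightly off the real torus.

\section{Preliminaries and notations}

\subsection{Schr\"odinger cocycle and Lyapunov exponent}

The transfer matrices of $Hq=Eq$ are
$$A(\theta)=\begin{pmatrix}\lambda V(\theta)-E&-1\\1&0\end{pmatrix},\qquad A_n(\theta)=A(\theta+(n-1)\omega)\cdots A(\theta).$$
The upper left entry of $A_n(\theta)$ is the determinant of the restriction of $H-E$ to $[0,n-1]$. For every $\omega$, rationally independent or not, we put
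$$L(E,\lambda,\omega)=\lim_{n\to\infty}\frac1n\int_{\T^d}\log\|A_n(\theta)\|\,d\theta.$$
By subadditivity the limit is an infimum. If $|E|\geq3+|\lambda V|_r$, the solution with $q_{-1}=0$, $q_0=1$ at least doubles at each step, so $L\geq\log2$. Hence only a compact set of energies matters.

The Thouless formula (see \cite{DF}), applied on each orbit closure and then integrated, gives
\begin{equation}\label{thouless}
L(E,\lambda,\omega)=\int\log|E-E'|\,dN(E'),
\end{equation}
where $dN$ is the average over $\theta$ of the spectral measure at the site $0$.

We use the continuity theorem of Bourgain \cite{B05}, in the form given by Powell \cite{P}: {\it the Lyapunov exponent of an analytic $SL(2,\C)$ cocycle on $\T^d$ is jointly continuous in the cocycle and the frequency, at every rationally independent frequency.} By compactness it yields the following.

\begin{Lemma}\label{open}
Let $\omega_0$ be rationally independent and $\Lambda\subset\R$ be compact. Suppose that, for the potential $V_0$, we have $L(E,\lambda,\omega_0)>0$ on $\R\times\Lambda$. Then $L$ has a positive lower bound on $\R\times\Lambda$, uniform over all $V$ near $V_0$ and all rationally independent $\omega$ near $\omega_0$.
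\end{Lemma}

We also need the avalanche principle \cite[Proposition 2.2]{GS}, for four matrices only.

\begin{Lemma}\label{AP}
There is an absolute constant $\mu_0$ with the following property. Let $g_1,\dots,g_4\in SL(2,\R)$ satisfy $\|g_i\|\geq\mu\geq\mu_0$ and
$\log\|g_{i+1}\|+\log\|g_i\|-\log\|g_{i+1}g_i\|<\frac12\log\mu$. Then
$$\log\|g_4g_3g_2g_1\|\geq\sum_{i=1}^3\log\|g_{i+1}g_i\|-\log\|g_2\|-\log\|g_3\|-1.$$
\end{Lemma}

\subsection{Rational frequencies}

Let $\omega_*$ have finite order $p\geq3$ in $\T^d$. For this frequency, set
$$\Delta(\theta)={\rm tr}A_p(\theta),\qquad \ell(\theta)=\frac1p\log\big(\text{spectral radius of }A_p(\theta)\big).$$
The function $\ell\geq0$ is continuous in $(\theta,E,\lambda)$, also for complex $\theta$. It is positive exactly when $\Delta\notin[-2,2]$, and
\begin{equation}\label{Lrat}
L(E,\lambda,\omega_*)=\int_{\T^d}\ell(\theta)\,d\theta.
\end{equation}

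For real $\theta$, let $E_1(\kappa,\theta)\leq\dots\leq E_p(\kappa,\theta)$ be the eigenvalues of the Floquet matrix
$$(H(\kappa,\theta)\psi)_n=-e^{{\rm i}\kappa}\psi_{n+1}-e^{-{\rm i}\kappa}\psi_{n-1}+\lambda V(\theta+n\omega_*)\psi_n,\quad n\in\Z/p\Z.$$
The $b$-th {\bf band} is $I_b(\theta)=\{E_b(\kappa,\theta):0\leq\kappa\leq\pi/p\}$. Since $\|\partial_\kappa H(\kappa,\theta)\|\leq2$,
\begin{equation}\label{width}
|I_b(\theta)|\leq2\pi/p.
\end{equation}
Let $N_\theta$ be the integrated density of states of the periodic operator with phase $\theta$. We recall from Floquet theory (see \cite{DF}):
\begin{itemize}
\item[(F1)] The union of the bands is $\{E:|\Delta|\leq2\}$. Two bands can meet only at a {\bf closed gap}, that is, an energy where $A_p(\theta)=\pm I$. Such an energy is a double eigenvalue of $H(0,\theta)$ or of $H(\pi/p,\theta)$.
\item[(F2)] On $I_b(\theta)$, the function $N_\theta$ increases from $\frac{b-1}p$ to $\frac bp$, and $\Delta=2\cos(\pi pN_\theta)$. Moreover $\ell(\theta)=\int\log|E-E'|\,dN_\theta(E')$.
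\item[(F3)] If $p$ divides $n$, the restriction of the periodic operator to $[0,n-1]$ has $nN_\theta(E)+O(1)$ eigenvalues in $(-\infty,E]$.
\end{itemize}
By (F2), $N_\theta(E)$ is $\frac12$-H\"older continuous in $E$. By the min-max principle, it is then $\frac12$-H\"older continuous in $\theta$ too. The constants are uniform for bounded $\lambda$.

\begin{Lemma}\label{index}
Fix $E$, and let $\Gamma\subset\T^d$ be connected. Suppose that, for each $\theta\in\Gamma$, we have $|\Delta(\theta)|\leq2$ and $E$ is not a closed gap. Then there is one index $b$ such that $E\in I_b(\theta)$ for all $\theta\in\Gamma$.
\end{Lemma}
\begin{proof}
The $p$ sets $\{\theta\in\Gamma:E\in I_b(\theta)\}$ are closed in $\Gamma$. By (F1), they are disjoint and cover $\Gamma$.
\end{proof}

\subsection{Random potentials}\label{random}

Let $\cP$ be a finite-dimensional space of real trigonometric polynomials. Suppose that a Borel set $\mathcal N\subset C_r$ meets every affine space $V+\cP$ in a Lebesgue null set. Then $\mathcal N$ has probability zero for every random potential. Indeed, condition on the Fourier coefficients of degree higher than those occurring in $\cP$. The finitely many remaining ones have a joint density, and Fubini's theorem applies.

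All almost sure statements below are proved in this way. Their exceptional sets are Borel, because they arise by countable operations from open sets and from projections of closed sets along $\sigma$-compact parameter spaces.

\subsection{Notations}

\noindent 1) We write $\la u\ra$ for the mean of $u$ over the real torus, and $|\cdot|$ for the maximum norm of a vector or the Lebesgue measure of a set. For an integer $m\geq1$, let $\Lambda_m=\{\lambda:\frac1m\leq|\lambda|\leq m\}$.

\smallskip
\noindent 2) We fix once and for all a vector $v\in\R^d$ satisfying (\ref{dio}), with $\tau\geq1$.

\smallskip
\noindent 3) Parameters are displayed only when needed, as in $A_n(\theta;E,\lambda,\omega)$ and $\ell(\theta;E,\lambda)$.

\section{A one-phase criterion for positivity and its applications}

\subsection{The criterion}

Let $B:\{|\Im\theta|<r\}\to SL(2,\C)$ be holomorphic, $\Z^d$-periodic and real on $\T^d$. Suppose that $\log\|B\|\leq S$ for some $S\geq1$. Put
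$$B_n(\theta)=B(\theta+(n-1)v)\cdots B(\theta),\qquad u_n=\frac1{nS}\log\|B_n\|.$$
The functions $u_n$ are plurisubharmonic. Since $\|B^{-1}\|=\|B\|$,
\begin{equation}\label{inv}
0\leq u_n\leq1,\qquad |u_n(\theta+v)-u_n(\theta)|\leq2/n.
\end{equation}
We follow the scheme of \cite{GS}. What matters for us is that no constant in this subsection depends on $B$ or $S$.

\begin{Lemma}\label{psh}
With $\sigma=\frac2{2\tau+1}$, there are a constant $C$ and a sequence $\epsilon_n\to0$, depending only on $r$ and $v$, such that for $n>1/r$,
$$\int_{\T^d}|u_n-\la u_n\ra|^2\,d\theta\leq Cn^{-\sigma},\qquad \sup_{|\Im\theta|\leq1/n}u_n(\theta)\leq\la u_n\ra+\epsilon_n.$$
\end{Lemma}
\begin{proof}
A periodic subharmonic function of one variable, bounded by $1$ in modulus on a strip of width $r$, has Fourier coefficients at most $C/|k|$ \cite[Chapter 4]{Bbook}. Apply this in each variable, and Parseval's identity in the others. We get $\sum_{|k|>R}|\hat u_n(k)|^2\leq C/R$. By (\ref{inv}) and (\ref{dio}), $\sum_{0<|k|\leq R}|\hat u_n(k)|^2\leq CR^{2\tau}n^{-2}$. The choice $R=n^\sigma$ gives the first bound.

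Suppose that the second bound fails. Then there are cocycles and lengths $n_j\to\infty$ whose functions $u^{(j)}$ exceed $\la u^{(j)}\ra$ by a fixed amount at points $\theta_j$ with $\Im\theta_j\to0$. Along a subsequence, $u^{(j)}$ converges in $L^1_{\rm loc}$ to a bounded plurisubharmonic function $u$. By (\ref{inv}), $u$ is invariant under translation by $v$, hence under all real translations. So $u(x+{\rm i}y)=\phi(y)$ with $\phi$ convex, and in particular continuous. Hartogs' lemma gives $\limsup u^{(j)}(\theta_j)\leq\phi(0)$.

On the other hand, the functions $y\mapsto\int u^{(j)}(x+{\rm i}y)\,dx$ are convex and uniformly bounded, and they tend to $\phi$ in $L^1_{\rm loc}$. They therefore converge pointwise, and $\la u^{(j)}\ra\to\phi(0)$. This is a contradiction.
\end{proof}

\begin{Proposition}\label{criterion}
For each $0<\gamma<1$ there is $K_0=K_0(\gamma,r,v)>1/r$ with the following property. Let $K\geq K_0$ be even and $a\geq2\gamma$. If
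$$\la u_1\ra\leq a\qquad\text{and}\qquad \sup_{|\Im\theta|\leq1/K}u_K(\theta)\geq a-\frac\gamma{200},$$
then $\lim_{n\to\infty}\la u_n\ra\geq\frac9{10}\gamma$.
\end{Proposition}
\begin{proof}
For $j\geq0$ put $n_j=2^{j-1}K$, $a_j=\la u_{n_j}\ra$ and $\delta_j=a_j-a_{j+1}\geq0$. For $K_0$ large, subadditivity and Lemma \ref{psh} give $a\geq a_0\geq a_1\geq a-\gamma/100$. Hence $a_0\geq\gamma$ and $\delta_0\leq\gamma/100$. We show by induction that
\begin{equation}\label{ind}
a_j\geq\tfrac9{10}\gamma,\qquad \delta_j\leq\gamma/50.
\end{equation}

Assume (\ref{ind}) up to $j$, and write $n=n_j$. Consider the four numbers $u_n(\theta+lnv)$, $0\leq l\leq3$, and the three numbers $u_{2n}(\theta+lnv)$, $0\leq l\leq2$. By Lemma \ref{psh}, they are all within $\gamma/100$ of their means, except for $\theta$ in a set of measure at most $C\gamma^{-2}n^{-\sigma}$. Outside this set, the matrices $g_{l+1}=B_n(\theta+lnv)$ satisfy $\log\|g_i\|\geq\frac12\gamma nS=:\log\mu$, and
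$$\log\|g_{i+1}\|+\log\|g_i\|-\log\|g_{i+1}g_i\|\leq nS\Big(2\delta_j+\frac{4\gamma}{100}\Big)<\frac12\log\mu.$$
Lemma \ref{AP} then gives
$$4u_{4n}(\theta)\geq2\sum_{l=0}^2u_{2n}(\theta+lnv)-\sum_{l=1}^2u_n(\theta+lnv)-\frac1n.$$
On the exceptional set this inequality fails by at most $6$. Integrating, we obtain $4a_{j+2}\geq6a_{j+1}-2a_j-C\gamma^{-2}n^{-\sigma}$, and so
$$\delta_{j+1}\leq\tfrac12\delta_j+\eta_j,\qquad \eta_j:=C\gamma^{-2}n_j^{-\sigma}.$$
Take $K_0$ so large that $\sum_j\eta_j\leq\gamma/100$. Then $\delta_{j+1}\leq\gamma/50$, and
$\sum_{i\leq j+1}\delta_i\leq2\delta_0+2\sum_i\eta_i\leq\gamma/25$.
This proves (\ref{ind}) for $j+1$.
\end{proof}

\subsection{Application 1: frequencies near a rational one}

Let $\omega_*$ have order $p\geq3$. Given $w\in v+\Z^d$ and positive integers $K$, $M$, we set
\begin{equation}\label{omegaM}
\omega_M=\omega_*+\frac{w}{pM},\qquad n_M=KpM.
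\end{equation}
Then $pM\omega_M=v$ in $\T^d$. In particular $\omega_M$ is rationally independent, and $\omega_M\to\omega_*$. The freedom in the choice of $w$ will be used for Theorem \ref{explicit}.

\begin{Proposition}\label{near}
Let $V\in C_r$, and let $X\subset\R^2$ be a compact set on which $L(E,\lambda,\omega_*)>0$. There is an integer $K>1/r$ such that the following holds for every $w\in v+\Z^d$. Suppose that, whenever $M_j\to\infty$ and $(E_j,\lambda_j)\to(E,\lambda)$ in $X$,
\begin{equation}\label{hyp}
\limsup_{j\to\infty}\sup_{|\Im\theta|\leq1/K}\frac{\log\|A_{n_{M_j}}(\theta;E_j,\lambda_j,\omega_{M_j})\|}{n_{M_j}}\geq\min_{x\in\T^d}\frac1K\int_0^K\ell(x+sw;E,\lambda)\,ds.
\end{equation}
Then, for all large $M$, we have $L(E,\lambda,\omega_M)>0$ on $X$.
\end{Proposition}
\begin{proof}
Let $C_0\geq1$ bound $\log\|A(\theta)\|$ for $|\Im\theta|<r$ and $(E,\lambda)\in X$. By (\ref{Lrat}) and compactness, $L(\cdot,\cdot,\omega_*)\geq2C_0\gamma$ on $X$ for some $0<\gamma<1$.

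For $k\neq0$, the mean of $e^{2\pi{\rm i}sk\cdot w}$ over $s\in[0,K]$ has modulus at most $(\pi K\dist(k\cdot v,\Z))^{-1}$, a bound independent of $w$. The functions $\ell(\cdot\,;E,\lambda)$, $(E,\lambda)\in X$, are equicontinuous, so their Fej\'er sums approximate them uniformly. We can thus fix an even $K\geq K_0(\gamma,r,v)$ such that
\begin{equation}\label{erg}
\frac1K\int_0^K\ell(x+sw;E,\lambda)\,ds\geq L(E,\lambda,\omega_*)-\frac{C_0\gamma}{800}
\end{equation}
for all $x\in\T^d$, $w\in v+\Z^d$ and $(E,\lambda)\in X$.

If the conclusion fails, there are $M_j\to\infty$ and $(E_j,\lambda_j)\to(E,\lambda)$ in $X$ with $L(E_j,\lambda_j,\omega_{M_j})=0$. Write $L_*=L(E,\lambda,\omega_*)$, and take
$$B=A_{pM_j}(\cdot\,;E_j,\lambda_j,\omega_{M_j}),\qquad S=C_0pM_j,\qquad a=\frac{L_*}{C_0}+\frac\gamma{800}.$$
Since $pM_j\omega_{M_j}=v$, we have $B_n=A_{npM_j}$. For each fixed $n$, subadditivity gives
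$$\limsup_{j\to\infty}C_0\la u_1\ra\leq\frac1n\big\la\log\|A_n(\cdot\,;E,\lambda,\omega_*)\|\big\ra.$$
The right side tends to $L_*$ as $n\to\infty$, so $\la u_1\ra\leq a$ for large $j$. By (\ref{hyp}) and (\ref{erg}), for infinitely many $j$,
$$\sup_{|\Im\theta|\leq1/K}u_K(\theta)\geq\frac{L_*}{C_0}-\frac\gamma{400}\geq a-\frac\gamma{200}.$$
Proposition \ref{criterion} gives $L(E_j,\lambda_j,\omega_{M_j})=C_0\lim_n\la u_n\ra>0$, a contradiction.
\end{proof}

\subsection{Application 2: non-resonant boxes}

We now verify (\ref{hyp}) for almost every potential, with $w=v$. Fix $\omega_*$ and $K$. Let $H^M_x$ be the restriction to $[0,n_M-1]$ of the operator $H$ with frequency $\omega_M$ and phase $x\in\T^d$.

\begin{Lemma}\label{count}
Fix $V$, and let $(E,\lambda)$ range over a compact set. If $M\geq2$ and $\dist(E,\sigma(H^M_x))\geq M^{-5}$, then
$$\frac1{n_M}\log\|A_{n_M}(x;E,\lambda,\omega_M)\|\geq\frac1K\int_0^K\ell(x+sv;E,\lambda)\,ds-CM^{-1/4}\log M,$$
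with $C$ independent of $M,x,E,\lambda$.
\end{Lemma}
\begin{proof}
Let $F_M(E')$ be the proportion of eigenvalues of $H^M_x$ in $(-\infty,E']$, and let $F=\frac1K\int_0^KN_{x+sv}\,ds$.

Cut $[0,n_M-1]$ into blocks of length $p\lfloor\sqrt M\rfloor$, the last one possibly shorter. Decoupling them is a perturbation of rank $O(\sqrt M)$. On the block which starts at the site $spM$, the potential differs by $O(M^{-1/2})$ from the periodic potential with frequency $\omega_*$ and phase $x+sv$. The min-max principle, (F3) and the H\"older continuity of $N_\theta(E')$ therefore give
$$\sup_{E'}|F_M(E')-F(E')|\leq CM^{-1/4}.$$

The function $f(E')=\log\max\{|E-E'|,M^{-5}\}$ has variation $O(\log M)$ on a bounded interval containing all the spectra. By the hypothesis and an integration by parts,
$$\frac1{n_M}\log|\det(H^M_x-E)|=\int f\,dF_M\geq\int f\,dF-CM^{-1/4}\log M.$$
Since $f(E')\geq\log|E-E'|$, the lemma follows from (F2).
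\end{proof}

The set $\Gamma=\{l\omega_*+sv:\ 0\leq l<p,\ 0\leq s\leq K\}$ is a finite union of segments. As $d\geq2$, the difference set $\Gamma-\Gamma$ has measure zero. So we can fix $x_1,x_2,x_3\in\T^d$ such that the compact sets $\Gamma_i=x_i+\Gamma$ are disjoint. For every $M$, the matrix $H^M_{x_i}$ involves only the values of $V$ on $\Gamma_i$.

\begin{Lemma}\label{three}
Fix $m$. A random potential almost surely has the following property. For all large $M$,
\begin{equation}\label{sep}
\max_{1\leq i\leq3}\dist\big(E,\sigma(H^M_{x_i})\big)\geq M^{-5}\quad\text{for all }E\in\R,\ \lambda\in\Lambda_m.
\end{equation}
\end{Lemma}
\begin{proof}
Choose real trigonometric polynomials $f_1,f_2,f_3$ with $|f_i-1|\leq\frac16$ on $\Gamma_i$, and $|f_i|\leq\frac16$ on the other two sets. Fix $V\in C_r$ and $T>0$, and consider $V_t=V+\sum_it_if_i$ for $t\in[-T,T]^3$. By Subsection \ref{random}, it is enough to prove the property for almost every $t$.

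Given $t,t'$, choose $i$ with $|t_i-t_i'|=|t-t'|$. On $\Gamma_i$, the function $V_t-V_{t'}$ has constant sign and modulus at least $\frac12|t-t'|$. By the min-max principle,
\begin{equation}\label{move}
\text{every ordered eigenvalue of $H^M_{x_i}$ moves by at least }\frac{|t-t'|}{2m}.
\end{equation}

Put $\eta=M^{-5}$. The inequality in (\ref{sep}) can fail only for $E$ in a fixed bounded interval $J$. Take an $\eta$-net of $J\times\Lambda_m$ with $O(\eta^{-2})$ points. The eigenvalues are Lipschitz in $\lambda$, uniformly in $M$. So, if (\ref{sep}) fails for $V_t$, there are a point $(E,\lambda)$ of the net and indices $b_1,b_2,b_3\leq n_M$ such that, for each $i$, the $b_i$-th eigenvalue of $H^M_{x_i}$ is within $C\eta$ of $E$.

For a given point and given indices, such $t$ form a set of diameter $O(\eta)$, by (\ref{move}). Hence (\ref{sep}) fails on a set of measure at most
$$C\,\eta^{-2}\,n_M^3\,\eta^3\leq C'M^{-2}.$$
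The Borel--Cantelli lemma finishes the proof.
\end{proof}

\section{Proofs of the main results}

\subsection{Rational frequencies at which every energy meets a gap}

\begin{Lemma}\label{codim}
Let $p\geq3$ be odd, and $R(y)=\left(\begin{smallmatrix}y&-1\\1&0\end{smallmatrix}\right)$. The set
$$\mathcal M=\{y\in\R^p:\ R(y_{p-1})\cdots R(y_0)=\pm I\}$$
is a submanifold of codimension $3$.
\end{Lemma}
\begin{proof}
Put $\Pi_j=R(y_{j-1})\cdots R(y_0)$ and $\Pi_0=I$. We check that $\Pi_p:\R^p\to SL(2,\R)$ is a submersion at each point of $\mathcal M$. We have
$$\Pi_p^{-1}\,\partial_{y_j}\Pi_p=\Pi_j^{-1}\begin{pmatrix}0&0\\-1&0\end{pmatrix}\Pi_j.$$
This is a non-zero nilpotent matrix whose kernel is the line $l_j$ spanned by $\Pi_j^{-1}(0,1)^T$. The line $l_{j+1}$ is spanned by $\Pi_j^{-1}(1,y_j)^T$, so $l_{j+1}\neq l_j$. On $\mathcal M$ we also have $l_p=l_0$. Since $p$ is odd, at least three of the lines are distinct. Three non-zero nilpotent matrices with distinct kernels span $sl(2,\R)$, because three distinct points of a non-degenerate conic are not collinear.
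\end{proof}

\begin{Proposition}\label{gaps}
Let $d\geq2$, let $U\subset\T^d$ be open and non-empty, and fix $m$. For a random potential, almost surely there is $\omega_*\in U$ of finite order $p\geq3$ such that $L(E,\lambda,\omega_*)>0$ on $\R\times\Lambda_m$.
\end{Proposition}
\begin{proof}
Choose $\omega^0\in U$ of odd order $p_0$, and let $\omega^j=\omega^0+(3^{-j},0,\dots,0)$. The order $p_j$ of $\omega^j$ is odd and at least $3^j/p_0$. We consider only large $j$, so that $\omega^j\in U$ and $p_j\geq3$. Define two circles
$$\mathcal C_1=\{(0,s,0,\dots,0):s\in\T\},\qquad \mathcal C_2=\{(\sqrt2,s,0,\dots,0):s\in\T\}.$$
We claim that, almost surely, the following hold at the frequency $\omega^j$ for all large $j$ and all $(E,\lambda)\in\R\times\Lambda_m$.
\begin{itemize}
\item[(a)] On neither circle is there an index $b$ such that $E\in I_b(\theta)$ at all its points.
\item[(b)] On at least one of the circles, $E$ is nowhere a closed gap.
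\end{itemize}
Granting this, apply Lemma \ref{index} to the circle given by (b). In view of (a), we must have $|\Delta|>2$ somewhere on it. So $L(E,\lambda,\omega^j)>0$ by (\ref{Lrat}).

\smallskip
{\it Proof of (a).} Fix one of the circles, and let $z_i$ be its point with $s=\frac i{4p_0}$, $1\leq i\leq4$. Choose real trigonometric polynomials $f_i$ in the single variable $p_0\theta_2$, with $f_i(z_i)=1$ and $f_i(z_l)=0$ for $l\neq i$. They are invariant under translation by every $\omega^j$. Fix $V$, and put $V_t=V+\sum_it_if_i$ for $t\in[-T,T]^4$. On the orbit of $z_i$ we have $V_t=V+t_i$.

Suppose that, for the potential $V_t$, we have $E\in I_b(z_i)$ for all $i$. Then $E$ lies in a fixed bounded interval, and by (\ref{width}),
$$|E-\lambda t_i-E_b(0,z_i)|\leq2\pi/p_j,\qquad1\leq i\leq4,$$
where $E_b(0,z_i)$ refers to the potential $\lambda V$. This eigenvalue is Lipschitz in $\lambda$ with constant $|V|_r$.

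Replace $(E,\lambda)$ by a point of a $p_j^{-1}$-net with $O(p_j^2)$ elements. We see that $t$ lies in a cube of side $O(p_j^{-1})$ determined by this point and by $b$. These $O(p_j^3)$ cubes have total volume $O(p_j^{-1})$, which is summable in $j$. Now (a) follows from the Borel--Cantelli lemma and Subsection \ref{random}.

\smallskip
{\it Proof of (b).} Fix $j$ and $V$, and write $p=p_j$. If $z\in\mathcal C_1$ and $z'\in\mathcal C_2$, their two orbits under $\omega^j$ consist of $2p$ distinct points, since the first coordinate is rational on one and irrational on the other.

Let $\cP$ be the space of real trigonometric polynomials of degree at most $2p$. Its elements can take arbitrary values at any $2p$ distinct points: use products of the functions $\sum_i(1-\cos2\pi(\theta_i-y_i))$, each of which vanishes only at $y$. Consider the map
$$\cP\times\R\times(\R\setminus\{0\})\times\mathcal C_1\times\mathcal C_2\to\R^p\times\R^p$$
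which sends $(f,E,\lambda,z,z')$ to the values of $\lambda(V+f)-E$ along the two orbits. It is a submersion. By Lemma \ref{codim}, the preimage of $\mathcal M\times\mathcal M$ is a manifold of dimension $\dim\cP+4-6$. Its projection to $\cP$ has measure zero, and this proves (b).
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $U$ run over a countable base of non-empty open sets of $\T^d$. Let $\cG(U,m)$ be the set of $V\in C_r$ for which some rationally independent $\omega\in U$ satisfies $L(E,\lambda,\omega)>0$ on $\R\times\Lambda_m$. By Lemma \ref{open} this set is open. Put $\cG=\bigcap_{U,m}\cG(U,m)$.

Almost surely, a random potential $V$ satisfies Proposition \ref{gaps} for all $(U,m)$ and Lemma \ref{three} for all $(\omega_*,K,m)$, since these are countably many conditions. Fix such a $V$ and a pair $(U,m)$. Take $\omega_*\in U$ from Proposition \ref{gaps}, and then take $K$ from Proposition \ref{near} with
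$$X=\{|E|\leq3+m|V|_r\}\times\Lambda_m.$$
Let $M_j\to\infty$ and $(E_j,\lambda_j)\to(E,\lambda)$ in $X$. By Lemma \ref{three}, one of the three phases $x_i$ satisfies the hypothesis of Lemma \ref{count} for infinitely many $j$. That lemma and the continuity of $\ell$ give (\ref{hyp}) with $w=v$.

Hence, for large $M$, we have $\omega_M\in U$ and $L(\cdot,\cdot,\omega_M)>0$ on $X$, and so on $\R\times\Lambda_m$. This shows that $\cG$ has probability one. Every ball of $C_r$ carries a random potential, obtained by adding to its centre small independent Fourier coefficients which decay fast enough. Thus $\cG$ is dense.

Finally let $V\in\cG$. By Lemma \ref{open}, for each $m$ there is an open dense set $U_m\subset\T^d$ contained in $\cO_\lambda(V)$ for all $\lambda\in\Lambda_m$. This gives (1). The rationally independent points of $\bigcap_mU_m$ form a dense $G_\delta$ set on which (2) holds. \qed

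\subsection{Proof of Theorem \ref{explicit}}

Here we verify (\ref{hyp}) at a complex phase, in the spirit of \cite{He,SS}. We use an elementary adiabatic estimate.

\begin{Lemma}\label{adiabatic}
Let $G:[0,K]\to SL(2,\C)$ be continuous, with ${\rm tr}\,G(s)\notin[-2,2]$, and let $\mu(s)$ be its eigenvalue of modulus greater than $1$. Suppose that matrices $G^M_l$, $0\leq l<KM$, satisfy $\max_l\|G^M_l-G(l/M)\|\to0$ as $M\to\infty$ along some sequence. Then, along this sequence,
$$\liminf\frac1M\log\|G^M_{KM-1}\cdots G^M_0\|\geq\int_0^K\log|\mu(s)|\,ds.$$
\end{Lemma}
\begin{proof}
Write $G=P\,{\rm diag}(\mu,\mu^{-1})P^{-1}$ with $P$ continuous. Uniformly in $l$,
$$P(\tfrac{l+1}M)^{-1}\,G^M_l\,P(\tfrac lM)={\rm diag}\big(\mu(\tfrac lM),\mu(\tfrac lM)^{-1}\big)+o(1).$$
Since $\min|\mu|>1$, for large $M$ this matrix preserves the cone $\{|\xi_2|\leq|\xi_1|\}\subset\C^2$. On this cone it multiplies $|\xi_1|$ by at least $|\mu(l/M)|-o(1)$. Taking the product over $l$ gives the result.
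\end{proof}

Fix $\lambda\neq0$, and choose $r$ such that $V\in C_r$. Write $\theta=(\theta_1,\theta')$. Let $\omega_*=(a/p,0)$, where $p\geq3$ is odd, $a$ is coprime to $p$, and
\begin{equation}\label{plarge}
\frac{2\pi+4\pi|\lambda|}p<|\lambda|(\max W-\min W).
\end{equation}
Such points are dense in $\T\times\{0\}$. It suffices to show that each is a limit of points of $\cO_\lambda(V)$.

\smallskip
\noindent{\it Step 1. Barriers.} In the variable $\theta_1$, the trace $\Delta$ is a $\frac1p$-periodic trigonometric polynomial of degree $p$. Computing its top coefficients gives Chambers' formula
\begin{equation}\label{chambers}
\Delta(\theta)=Q\big(E-\lambda W(\theta')\big)+2\lambda^p\cos2\pi p\theta_1,
\end{equation}
with $Q$ a real polynomial.

The set $\Sigma=\{|Q|\leq2+2|\lambda|^p\}\subset\R$ is the union over $\theta_1$ of the spectra of the almost Mathieu operator with frequency $a/p$. By van Mouche's theorem \cite{vM}, for $p$ odd and $\lambda\neq0$ it consists of $p$ disjoint intervals. Each of them is therefore the range of one Floquet eigenvalue $E_b(\kappa,\theta_1)$ of that operator. This eigenvalue is $\frac1p$-periodic and $4\pi|\lambda|$-Lipschitz in $\theta_1$. By (\ref{width}), each interval has length at most the left side of (\ref{plarge}).

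So, for every $E$, the interval $E-\lambda W(\T^{d-1})$ is not contained in $\Sigma$. Let $J=\{|E|\leq3+|\lambda V|_r\}$. By compactness there is $\rho>0$ such that each $E\in J$ has a point $y=y(E)\in\T^{d-1}$ with
\begin{equation}\label{barrier}
|Q(E-\lambda W(\theta'))|\geq2+2|\lambda|^p+\rho\qquad\text{whenever }\dist(\theta',y)\leq\rho.
\end{equation}
In particular $L(E,\lambda,\omega_*)>0$ on $X=J\times\{\lambda\}$. Let $K$ be given by Proposition \ref{near}.

\smallskip
\noindent{\it Step 2. The direction of the drift.} Since $2pv_1$ is irrational, we can choose integers $R_i$ and numbers $w_i\in v_i+\Z$ such that
$$|w_i-2pR_iv_1|<\rho/K,\qquad2\leq i\leq d.$$
Put $w=(v_1,w_2,\dots,w_d)=(v_1,w')$. Then
\begin{equation}\label{cross}
s\in[0,K]\ \text{ and }\ 2psv_1\in\Z\quad\Longrightarrow\quad\dist(sw',\Z^{d-1})\leq\rho.
\end{equation}

\noindent{\it Step 3. A complex phase.} Let $M_j\to\infty$ and $E_j\to E$ in $J$. For small $\varepsilon\in(0,1/K)$, put $\theta^\varepsilon=({\rm i}\varepsilon,y(E))$. At the energy $E$, formula (\ref{chambers}) gives
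$$\Im\Delta(\theta^\varepsilon+sw)=-2\lambda^p\sin(2\pi psv_1)\sinh(2\pi p\varepsilon).$$
This vanishes only when $2psv_1\in\Z$. For such $s\in[0,K]$, by (\ref{barrier}) and (\ref{cross}),
$$|\Delta(\theta^\varepsilon+sw)|\geq2+\rho-2|\lambda|^p(\cosh2\pi p\varepsilon-1)>2$$
if $\varepsilon$ is small. Hence $G(s)=A_p(\theta^\varepsilon+sw;E,\lambda,\omega_*)$ has its trace outside $[-2,2]$ for all $s\in[0,K]$.

Apply Lemma \ref{adiabatic} to $G_l^{M_j}=A_p(\theta^\varepsilon+lw/M_j;E_j,\lambda,\omega_{M_j})$. The product of these matrices is $A_{n_{M_j}}(\theta^\varepsilon)$. So the left side of (\ref{hyp}) is at least $\frac1K\int_0^K\ell(\theta^\varepsilon+sw)\,ds$. Letting $\varepsilon\to0$, we obtain (\ref{hyp}).

By Proposition \ref{near} and Lemma \ref{open}, $\omega_M\in\cO_\lambda(V)$ for all large $M$. \qed

\subsection{Proof of Theorem \ref{every}}

Let $Z(\lambda,\omega)=\{E\in\R:L(E,\lambda,\omega)=0\}$. We use the following fact twice. If probability measures on a fixed compact interval converge weakly, then their convolutions with a locally integrable function converge in $L^1_{\rm loc}(\R)$. This holds because translation is continuous in $L^1_{\rm loc}$.

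The moments of the measure $dN$ in (\ref{thouless}) are continuous in $(\lambda,\omega)$. So $L(\cdot,\lambda,\omega)$ depends continuously on $(\lambda,\omega)$ in $L^1_{\rm loc}$, and $|Z(\lambda,\omega)|$ is upper semicontinuous. This semicontinuity argument goes back to Avila and Damanik \cite{AD}. It shows that the sets
$$U_m=\{\omega:\ |Z(\lambda,\omega)|<1/m\ \text{ for all }\lambda\in\Lambda_m\}$$
are open.

If $\omega\in\bigcap_mU_m$ is rationally independent and $\lambda\neq0$, then $L>0$ at almost every energy. By the Ishii--Pastur theorem (see \cite{DF}), there is no absolutely continuous spectrum for almost every $\theta$. The same then holds for every $\theta$, since the absolutely continuous spectrum is constant on a minimal family \cite{LS}. It remains to prove that $U_m$ meets every non-empty open set $U$.

\smallskip
\noindent{\it Step 1. The frequencies.} The convex hull of the Fourier support of $V$ is symmetric about the origin. By assumption, it has two linearly independent vertices $k_0$ and $k_1$. Choose a prime $s$ and $\omega^0\in U$ with $s\omega^0\in\Z^d$ and $k_1\cdot\omega^0\notin\Z$. Choose $h\in\Z^d$ with $k_0\cdot h=0$ and $k_1\cdot h\neq0$. For large primes $s_j\to\infty$, put $\omega^j=\omega^0+h/s_j\in U$. Then $sk_0\cdot\omega^j\in\Z$, and both $\omega^j\in\T^d$ and $k_1\cdot\omega^j\in\T$ have order $p_j=ss_j$.

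Suppose that no $\omega^j$ belongs to $U_m$. Then there are $\lambda_j\in\Lambda_m$ such that $Z_j=Z(\lambda_j,\omega^j)$ has measure at least $1/m$. In the next two steps we work with the parameters $(\lambda_j,\omega^j)$.

\smallskip
\noindent{\it Step 2. Gaps are open.} Take $\xi\in\R^d$ such that $k\mapsto k\cdot\xi$ attains its maximum over the Fourier support only at $k_1$. Let $\theta=-{\rm i}y\xi$ with $y\to+\infty$. Then
$$\frac{H(\kappa,\theta)}{\lambda_j\hat V(k_1)e^{2\pi{\rm i}k_1\cdot\theta}}\longrightarrow{\rm diag}\big(e^{2\pi{\rm i}nk_1\cdot\omega^j}\big)_{0\leq n<p_j},$$
and the limit has simple spectrum. Let $\mathcal D_j(\theta)$ be the product of the discriminants of the characteristic polynomials of $H(0,\theta)$ and $H(\pi/p_j,\theta)$. We conclude that $\mathcal D_j$ is a non-zero trigonometric polynomial. By (F1), closed gaps occur only at its zeros.

\smallskip
\noindent{\it Step 3. The density of states depends on the phase.} Let $f(\theta)$ be the diagonal entry of $H^s$ at the site $0$. It equals $\lambda_j^sV(\theta)^s$ plus products of at most $s-2$ translates of $\lambda_jV$. Since $k_0$ is a vertex, $\hat f(sk_0)=(\lambda_j\hat V(k_0))^s$. Because $sk_0\cdot\omega^j\in\Z$, the function
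$$\theta\mapsto\int E^s\,dN_\theta(E)=\frac1{p_j}\sum_{n=0}^{p_j-1}f(\theta+n\omega^j)$$
has the same Fourier coefficient at $sk_0$. Its oscillation is thus bounded below, independently of $j$. So we can choose real phases $x_j,x_j'$, with $\mathcal D_j(x_j)\neq0$, such that the $s$-th moment of
$$\nu_j=dN_{x_j}-dN_{x'_j}$$
stays away from $0$. Along a subsequence both measures converge weakly, and $\nu_j\to\nu\neq0$.

\smallskip
\noindent{\it Step 4. Contradiction.} On a straight segment from $x_j$ to $x_j'$, the function $\mathcal D_j$ has finitely many zeros. Hence only finitely many energies are closed gaps at some point of this segment. For $E\in Z_j$, we have $\ell\equiv0$ on $\T^d$ by (\ref{Lrat}). So Lemma \ref{index} and (F2) give $|N_{x_j}(E)-N_{x'_j}(E)|\leq1/p_j$ for all but finitely many $E\in Z_j$.

For $\Im z\geq0$, put
$$\Phi_j(z)=\int\log(z-E')\,d\nu_j(E'),$$
with the argument in $[0,\pi]$, and define $\Phi$ from $\nu$ in the same way. On the real line,
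$$\Phi_j=\ell(x_j)-\ell(x_j')-{\rm i}\pi(N_{x_j}-N_{x'_j}).$$
Therefore $|\Phi_j|\leq\pi/p_j$ almost everywhere on $Z_j$. The sets $Z_j$ lie in a fixed bounded interval, and $\Phi_j\to\Phi$ in $L^1_{\rm loc}(\R)$. It follows that the boundary values of $\Phi$ vanish on a set of measure at least $1/m$.

The imaginary part of $\Phi$ is bounded, so $e^{{\rm i}\Phi}-1$ is a bounded holomorphic function in the upper half-plane. By the boundary uniqueness theorem it vanishes identically. Then $\Phi'(z)=\int(z-E')^{-1}d\nu(E')$ is zero, which contradicts $\nu\neq0$. \qed

\appendix
\section{Appendix: proof of Proposition \ref{known}}

\noindent{\bf Part (1).} This is the theorem of Bourgain and Goldstein \cite{BG}, given for all $d$ in \cite[Theorem 10.1]{Bbook}: {\it for analytic $V$ and a fixed phase, if $L$ has a positive lower bound over all energies and all frequencies in a Diophantine class, then Anderson localization holds for almost every frequency in that class.}

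We use it in its customary local form, with the frequencies restricted to a cube on which the lower bound holds. The proof is the same, since the restriction only adds $2d$ linear inequalities to the semi-algebraic sets involved. The set $\cO_\lambda(V)$ is a countable union of such cubes. No other statement of this paper depends on part (1).

\medskip
\noindent{\bf Part (2).} Bounds of this kind are due to Han and Jitomirskaya \cite{HJ}. We recall the argument. Let $E_*=4+|\lambda V|_r$, and let $z$ range over the rectangle $|\Re z|\leq E_*$, $0\leq\Im z\leq1$. There $L(z)$ is continuous, and $L(z)\geq L(\Re z)\geq\gamma>0$ by (\ref{thouless}). Furman's uniform upper bound for uniquely ergodic systems \cite{Fu}, together with compactness, gives for every $\delta>0$
$$\|A_n(\theta;z)\|\leq C_\delta\, e^{n(L(z)+\delta)}\quad\text{for all }\theta,\ z,\ n.$$
By the product rule, the gradient of $A_n$ in $\theta$ is at most $C'_\delta\, ne^{n(L(z)+\delta)}$. At some phase we have $\|A_n\|\geq e^{nL(z)}$. So, for large $n$, the bound $\|A_n\|\geq\frac12e^{n\gamma}$ holds on a ball of radius $e^{-2\delta n}$.

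As $\omega$ is Diophantine, every forward or backward orbit enters this ball within $Ce^{b\delta n}$ steps, with $b=b(\omega)$. Put $A_{-l}(\theta)=A_l(\theta-l\omega)^{-1}$, so that $\|A_n(\theta+l\omega)\|\leq\|A_{l+n}(\theta)\|\,\|A_l(\theta)\|$ for all $l\in\Z$. Since $\delta$ is arbitrary, for every $\beta>0$ we get
$$\max_{0\leq\pm l<R}\|A_l(\theta;z)\|^2\geq c_\beta R^\beta,\qquad R\geq1,$$
uniformly in $z$ and $\theta$.

Let $q(0)$ be the unit vector at the site $0$, and $t\geq1$. The bound of Damanik and Tcheremchantsev \cite[Theorem 1]{DT} states that
$$\sum_{\pm n>R}|q_n(t)|^2\leq Ce^{-cR}+Ct^4\int_{-E_*}^{E_*}\Big(\max_{0\leq\pm l<R}\|A_l(\theta;E+{\rm i}/t)\|^2\Big)^{-1}dE.$$
The right side is at most $C_\beta t^4R^{-\beta}$. Using this for $R\geq t^\varepsilon$ with $\beta$ large, we obtain $\|q(t)\|_D=O(t^\varepsilon)$. By translation and linearity, the same holds for all finitely supported data.

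If only $\|q(0)\|_D<\infty$, write $q(0)$ as a finitely supported vector plus a remainder of arbitrarily small $\ell^2$ norm. Applying (\ref{upper}) to the remainder gives $\|q(t)\|_D=o(t)$. \qed

\end{document}
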